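\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs,booktabs,enumerate}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\mE}{\mathbb E}
\newcommand{\mP}{\mathbb P}
\newcommand{\bC}{\mathbf C}
\newcommand{\sI}{\mathscr I}
\newcommand{\dif}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{{\bar\beta}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sg}[1]{^{\langle #1\rangle}}
\allowdisplaybreaks

\begin{document}

\title[SQG with space-time white noise]{Global well-posedness of the SQG equation with space-time white noise in the full subcritical regime}
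\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the surface quasi-geostrophic equation on the torus, with dissipation $(-\Delta)^{\gamma/2}$ and additive space-time white noise, is globally well-posed for every $\gamma\in(\frac43,2]$. The bound $\gamma>\frac43$ is exactly the condition of subcriticality. We also show that the equation has a unique invariant measure, which attracts all solutions exponentially fast in total variation. The solutions are distributions and the energy is supercritical for $\gamma<2$. Our a priori estimate is a substitute for the $L^p$ maximum principle. It rests on a splitting of the solution into a function and a small distribution, chosen at each time by a convex minimization.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the dissipative surface quasi-geostrophic equation (SQG for short) with additive noise on $\T^2=\R^2/(2\pi\Z)^2$:
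\begin{equation}\label{sqg}
\dif\theta+\big(\Lambda^\gamma\theta+u\cdot\nabla\theta\big)\dif t=\dif W,\qquad u=R^\perp\theta:=\nabla^\perp\Lambda^{-1}\theta,\qquad \theta(0)=\theta_0,
\end{equation}
where $\Lambda=(-\Delta)^{1/2}$, $\gamma\in(1,2]$, $\theta$ has mean zero, and
$$
W_t=\sum_{k\in\Z^2\setminus\{0\}}\sigma_kW^k_te_k .
$$
Here $(e_k)$ is the real trigonometric orthonormal basis of the mean-zero functions in $L^2$, and the $W^k$ are independent Brownian motions. The case of main interest is $\sigma_k\equiv1$, in which $\partial_tW$ is space-time white noise.

\medskip

Without noise, \eqref{sqg} describes the temperature on the boundary of a rotating stratified fluid. It is also a standard model for vortex stretching in three dimensions \cite{CMT94}. Smooth solutions are global for $\gamma>1$ \cite{Res95,CW99} and for $\gamma=1$ \cite{KNV07,CV10}. The critical Lebesgue space is $L^{2/(\gamma-1)}$, so the $L^2$ energy does not suffice when $\gamma<2$. One needs the maximum principle, that is, the decay of the higher $L^p$ norms \cite{Res95,CC04}. The same principle gives global well-posedness for $\gamma>1$ when the noise is regular in space \cite{RZZ15}.

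\medskip

White noise removes this tool. The solution of the linear equation has regularity just below $\frac\gamma2-1\le0$, and all its $L^p$ norms are infinite. Under the scaling $\theta\mapsto\lambda^{\gamma-1}\theta(\lambda^\gamma t,\lambda x)$ the noise is multiplied in law by $\lambda^{3\gamma/2-2}$. Hence the equation is subcritical in the sense of \cite{Hai14} exactly when $\gamma>\frac43$. In the subcritical regime Forstner and Saal \cite{FS21} constructed solutions locally in time by means of regularity structures. For $\gamma<\frac32$, Hofmanov\'a, Luo, Zhu and Zhu \cite{HLZZ24} used convex integration to construct infinitely many global solutions, and infinitely many stationary ones, in a weaker class; see also \cite{HZZ23,BLW24}. These results do not say whether the unique local solution can explode. To our knowledge this question has been open.

\medskip

The usual routes to global solutions of singular SPDEs are not available for \eqref{sqg}. There is no strong damping as in the $\Phi^4$ model \cite{GH19}. The Gaussian invariant measure of the linear equation is built on the $H^{\gamma/2}$ norm, which the inviscid flow does not conserve, so the argument of \cite{DD02} does not apply. The recent results \cite{ES26,SS26} concern local nonlinearities and bounded solutions. The closest works are those of Hairer and Rosati \cite{HR24} and Hairer and Zhao \cite{HZ25} on the two-dimensional Navier--Stokes equations. Their energy estimates use that $L^2$ is critical and that the linear solution is log-correlated. Both properties fail for \eqref{sqg} as soon as $\gamma<2$.

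\subsection{Main results}

Put $\beta_*:=(\gamma-1)\wedge\frac12$. Our assumption on the noise is:
\begin{enumerate}[{\bf (H)}]
\item For some $\alpha\in(0,\beta_*)$ and $c_0>0$, we have $|\sigma_k|\le c_0|k|^{\alpha+\gamma/2-1}$ for all $k$.
\end{enumerate}
It places the linear solution in $\bC^{-\beta}$ for every $\beta>\alpha$. The spaces $\bC^s$ are defined in Section \ref{sec:besov}, and solutions in Definition \ref{def:sol}. We write $W^L$ for the part of $W$ with $|k|\le2^L$.

\begin{theorem}\label{main}
Let $\gamma\in(1,2]$, assume {\bf (H)}, and let $\beta\in(\alpha,\beta_*)$. For every $\theta_0\in\bC^{-\beta}$, equation \eqref{sqg} has a unique solution $\theta$, which almost surely belongs to $C([0,\infty);\bC^{-\beta})$. It is the almost sure limit, locally uniformly in time, of the solutions driven by $W^L$. Moreover, there is an $M>0$ such that for all $m\ge1$,
\begin{equation}\label{mom}
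\sup_{t\ge0}\mE\sup_{s\in[t,t+1]}\|\theta_s\|^m_{\bC^{-\beta}}\le C_m\big(1+\|\theta_0\|_{\bC^{-\beta}}\big)^{Mm}.
\end{equation}
\end{theorem}

Space-time white noise satisfies {\bf (H)} if and only if $\gamma>\frac43$. Let $P_t(\theta_0,\cdot)$ denote the law of $\theta_t$. Our main application is the following.

\begin{theorem}\label{white}
Let $\sigma_k\equiv1$, $\gamma\in(\frac43,2]$ and $\beta\in(1-\frac\gamma2,\beta_*)$. Then the conclusions of Theorem \ref{main} hold, and \eqref{sqg} has a unique invariant probability measure $\pi$ on $\bC^{-\beta}$. This measure has moments of all orders, and there are $C,c,M>0$ such that
$$
d_{\rm TV}\big(P_t(\theta_0,\cdot),\pi\big)\le C\big(1+\|\theta_0\|_{\bC^{-\beta}}\big)^Me^{-ct},\qquad t\ge0,\ \theta_0\in\bC^{-\beta}.
$$
\end{theorem}

\begin{remark}
No renormalization is needed. For $\gamma\le\frac32$, assumption {\bf (H)} admits every subcritical power law $\sigma_k=|k|^s$. For $\gamma>\frac32$ we do not treat the rougher noises with $\frac12\le\alpha<\gamma-1$. The null set in Theorem \ref{main} may depend on $\theta_0$. There is no conflict with \cite{HLZZ24}, since our uniqueness statement concerns solutions that are continuous in $\bC^{-\beta}$ with $\beta<\beta_*$.
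\end{remark}

\subsection{Sketch of proof and the structure of the paper}

We start from the method by which Zhang, Zhu and Zhu \cite{ZZZ22} obtained global bounds for singular Hamilton--Jacobi--Bellman equations. Following \cite{GH19}, they write a singular coefficient as a function plus a distribution that is controlled in a fixed negative H\"older norm, using a frequency threshold that depends on the position. They also divide the solution into a strongly damped piece, which carries the singular forcing, and a remainder, which is estimated by the maximum principle. As a result the size of the drift enters their bounds polynomially, and not through Gronwall's lemma.

In \eqref{sqg} the drift is the unknown, so the threshold cannot be prescribed. Heuristically, subtracting the linear solution above frequency $N$ requires $N^{\gamma-1}\gtrsim|u|$. White noise below that frequency then feeds $|\theta|^2$ at the rate $N^2\gtrsim|u|^{2/(\gamma-1)}$, which is too fast when $\gamma<2$. We therefore let a minimization choose the splitting. For large $p,q,K$ and suitable weights $b_j$, we consider
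\begin{equation}\label{intro:E}
E(\theta)=\min\Big\{\frac1p\|w\|_p^p+\frac Kq\sum_j\|z^j/b_j\|_q^q\ :\ \theta=w+\sum_j\Delta_jz^j\Big\}.
\end{equation}
This is a $K$-functional of real interpolation. Splittings of this type go back, in fluid dynamics, to Calder\'on \cite{Cal90} and Gallagher and Planchon \cite{GP02}, and a cutoff depending on a norm of the solution is used in \cite{HR24}. Here the minimum itself serves as a Lyapunov function. Its derivative is $g=|w|^{p-2}w$, and at the minimum $z^j$ is an increasing function of $\Delta_jg$. This has three consequences.
\begin{enumerate}[$\bullet$]
\item The transport of $w$ by the full velocity contributes nothing, as in the maximum principle.
\item The transport of $z^j$ reduces to a commutator. It sees only increments of the velocity and is absorbed by the $L^p$ dissipation of $w$. The size of $u$ never appears.
\item In It\^o's formula we may assign the high frequencies of the noise to the $z^j$, which are damped at the rate $2^{j\gamma}$.
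\end{enumerate}

Section \ref{sec:pre} contains the function spaces and the local theory. In Section \ref{sec:split} we study \eqref{intro:E} and prove the deterministic estimate on which everything rests (Theorem \ref{th:coer}). Section \ref{sec:smooth} gives bounds for smooth noise that are uniform in the cutoff. Theorem \ref{main} is proved in Section \ref{sec:rough} and Theorem \ref{white} in Section \ref{sec:white}. Appendix \ref{app} justifies It\^o's formula for $E$, in the form of an inequality.

\subsection{Conventions and notations}

We write $A\lesssim B$ if $A\le CB$ for a constant that depends only on fixed parameters, and $A\asymp B$ if also $B\lesssim A$. The torus carries the normalized Lebesgue measure, and functions on it are viewed as periodic functions on $\R^2$.
$$
\begin{tabular}{c|c}\toprule
$\|\cdot\|_r$: norm of $L^r(\T^2)$; \ $r'=r/(r-1)$ & $\la\cdot,\cdot\ra$: pairing in $L^2(\T^2)$\\\midrule
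$a\sg{r}:=\operatorname{sgn}(a)|a|^r$ & $\delta_hf:=f(\cdot+h)-f$\\\midrule
$S_t:=e^{-t\Lambda^\gamma}$ & $\sI f(t):=\int_0^tS_{t-s}f(s)\dif s$\\\midrule
$C_T\bC^s:=C([0,T];\bC^s)$ & $d_{\rm TV}(\nu,\nu'):=\sup_A|\nu(A)-\nu'(A)|$\\\midrule
$V$, $E$: see \eqref{defV}, \eqref{defE} & $g,g_j,Y_j,D$: see \eqref{defg}, \eqref{defD}\\\bottomrule
\end{tabular}
$$

\section{Preliminaries}\label{sec:pre}

\subsection{Besov spaces and a positivity lemma}\label{sec:besov}

Fix a smooth radial function $\varphi\ge0$ on $\R^2$, supported in $\{\frac12\le|\xi|\le2\}$, with $\sum_{j\in\Z}\varphi(2^{-j}\xi)=1$ for $\xi\ne0$. For $j\ge0$ let $\Delta_j$ be the Fourier multiplier with symbol $\varphi(2^{-j}\cdot)$. Thus
$$
\Delta_jf(x)=\int_{\R^2}\psi_j(h)f(x+h)\dif h,\qquad \psi_j=4^j\psi(2^j\cdot),
$$
with $\psi$ an even Schwartz function, and $f=\sum_{j\ge0}\Delta_jf$ if $f$ has mean zero. Put $\widetilde\Delta_j:=\sum_{i\ge0,\,|i-j|\le1}\Delta_i$, so that $\widetilde\Delta_j\Delta_j=\Delta_j$. For $s\in\R$, the space $\bC^s$ is the completion of the mean-zero trigonometric polynomials under
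$$
\|f\|_{\bC^s}:=\sup_{j\ge0}2^{js}\|\Delta_jf\|_\infty .
$$
We recall Bernstein's inequality \cite{BCD11}: if $f$ has spectrum in $\{|k|\le2^{j+2}\}$, then
\begin{equation}\label{bern}
\|f\|_{r_2}\lesssim2^{2j(1/r_1-1/r_2)}\|f\|_{r_1},\qquad1\le r_1\le r_2\le\infty.
\end{equation}
Plancherel's identity gives
\begin{equation}\label{incr}
\|\delta_hf\|_2\le2|h|^{s/2}\|\Lambda^{\gamma/2}f\|_2,\qquad h\in\R^2,\ 0<s\le\gamma.
\end{equation}
We also use, for fixed $r>0$, the elementary relation
\begin{equation}\label{elem}
|a\sg{r}-b\sg{r}|\asymp|a-b|\,(|a|+|b|)^{r-1},\qquad a\ne b.
\end{equation}

The next lemma combines the Stroock--Varopoulos inequality with a generalized Bernstein inequality (see \cite{CMZ07,Li13}). We include the short proof.

\begin{lemma}\label{lem:pos}
Let $r\in(1,\infty)$ and $j\ge0$, and let $\phi\in C^2(\T^2)$ satisfy $\widehat\phi(k)=0$ for $|k|<2^{j-1}$. Then, with constants independent of $j$,
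$$
\la\Lambda^\gamma\phi,\phi\sg{r-1}\ra\gtrsim\|\Lambda^{\gamma/2}\phi\sg{r/2}\|_2^2\gtrsim2^{j\gamma}\|\phi\|_r^r .
$$
\end{lemma}

\begin{proof}
By \eqref{elem},
$$
Q(h):=\la2\phi-\phi(\cdot+h)-\phi(\cdot-h),\phi\sg{r-1}\ra=\la\delta_h\phi,\delta_h\phi\sg{r-1}\ra\asymp\|\delta_h\phi\sg{r/2}\|_2^2 .
$$
If $\gamma<2$, then $\la\Lambda^\gamma\phi,\phi\sg{r-1}\ra=c_\gamma\int_{\R^2}Q(h)|h|^{-2-\gamma}\dif h$, and the first inequality follows from Plancherel's identity. If $\gamma=2$, the pairing equals $\lim_{t\to0}t^{-2}(Q(t,0)+Q(0,t))$, and we use Fatou's lemma on the Fourier side.

Now take an even Schwartz function $\chi$ with $\int\chi=1$ whose Fourier transform is supported in $\{|\xi|<\frac12\}$, and put $\chi_j=4^j\chi(2^j\cdot)$. Then $\chi_j*\phi=0$. Hence, by \eqref{incr},
$$
2\|\phi\|_r^r=\int_{\R^2}\chi_j(h)Q(h)\dif h\lesssim2^{-j\gamma}\|\Lambda^{\gamma/2}\phi\sg{r/2}\|_2^2 .\qedhere
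$$
\end{proof}

\subsection{Estimates of the linear equation}

It is classical that $\|S_t\Delta_jf\|_\infty\lesssim e^{-ct2^{j\gamma}}\|\Delta_jf\|_\infty$ (see \cite{HK07}). Consequently $S_t$ is strongly continuous on $\bC^s$, and for $0\le r<\gamma$,
\begin{equation}\label{schauder}
\|S_tf\|_{\bC^{s+r}}\lesssim t^{-r/\gamma}\|f\|_{\bC^s},\qquad\|\sI f\|_{C_T\bC^{s+r}}\lesssim T^{1-r/\gamma}\|f\|_{C_T\bC^s}.
\end{equation}
Let $Z_t:=\int_0^tS_{t-s}\dif W_s$, and define $Z^L$ in the same way from $W^L$.

\begin{lemma}\label{lem:Z}
Assume {\bf (H)}, and let $\beta>\alpha$ and $T>0$. Then $\|Z\|_{C_T\bC^{-\beta}}$ has moments of all orders, and $Z^L\to Z$ in $C_T\bC^{-\beta}$ almost surely.
\end{lemma}

\begin{proof}
For $r\in[0,1]$,
$$
\mE|\Delta_j(Z_t-Z_s)(x)|^2\lesssim\sum_{|k|\asymp2^j}\sigma_k^2|k|^{-\gamma}\big(|k|^\gamma|t-s|\big)^r\lesssim2^{j(2\alpha+r\gamma)}|t-s|^r .
$$
The same bound holds for $Z-Z^L$, whose blocks with $j<L$ vanish. Take $r>0$ small. Gaussian moment equivalence, \eqref{bern} and Kolmogorov's criterion give the moments of $Z$, as well as $\mE\|Z-Z^L\|_{C_T\bC^{-\beta}}\lesssim2^{-cL}$. The Borel--Cantelli lemma finishes the proof.
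\end{proof}

\subsection{The nonlinear term and local solutions}

For smooth mean-zero $f,g$ put
$$
B(f,g):=\tfrac12\big(R^\perp f\cdot\nabla g+R^\perp g\cdot\nabla f\big)=\tfrac12\operatorname{div}\big(gR^\perp f+fR^\perp g\big).
$$
The interaction of two high frequencies gains one derivative. This cancellation is well known from the theory of weak solutions \cite{Res95,Mar08}. We need it in the following form.

\begin{lemma}\label{lem:null}
Let $0\le l\le m$, and let $f$ and $g$ have spectra in $\{2^{l-1}\le|k|\le2^{l+1}\}$ and $\{2^{m-1}\le|k|\le2^{m+1}\}$, respectively. Then for all $j\ge0$ and $r\in[1,\infty]$,
$$
\|\Delta_jB(f,g)\|_r\lesssim2^{2j-m}\mathbf 1_{\{j\le m+2\}}\|f\|_\infty\|g\|_r .
$$
\end{lemma}

\begin{proof}
The block vanishes for $j>m+2$. If $l\le m-3$, it also vanishes for $j<m-2$. In this case the claim follows from the divergence form of $B$, because $R^\perp$ is bounded on every $L^r$ for functions with spectrum in a dyadic annulus.

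Let $m-2\le l\le m$. With $\zeta=\xi+\eta$, the symbol of $B$ is
$$
\frac{\xi^\perp\cdot\eta}2\Big(\frac1{|\eta|}-\frac1{|\xi|}\Big)=\frac{(\xi^\perp\cdot\zeta)\,((\xi-\eta)\cdot\zeta)}{2|\xi||\eta|(|\xi|+|\eta|)}=\sum_{a,b=1}^2\zeta_a\zeta_b\,n_{ab}(\xi,\eta).
$$
Here $n_{ab}$ is homogeneous of degree $-1$ and smooth where $\xi\neq0$ and $\eta\ne0$. Cutting it off smoothly to $|\xi|\asymp|\eta|\asymp2^m$, we find
$$
B(f,g)(x)=2^{-m}\sum_{a,b}\partial_a\partial_b\iint N^m_{ab}(y,y')f(x+y)g(x+y')\dif y\,\dif y',
$$
with $\|N^m_{ab}\|_{L^1(\R^4)}$ independent of $m$. After applying $\Delta_j$, the two derivatives cost $4^j$.
\end{proof}

\begin{corollary}\label{cor:B}
Let $\beta\in(0,\frac12)$ and $s\ge-\beta$. Then
\begin{equation}\label{tame}
\|B(f,g)\|_{\bC^{s-1-\beta}}\lesssim\|f\|_{\bC^{-\beta}}\|g\|_{\bC^s}+\|g\|_{\bC^{-\beta}}\|f\|_{\bC^s}.
\end{equation}
If $s<0$, the second term on the right may be omitted.
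\end{corollary}

\begin{proof}
Decompose $f$ and $g$ into blocks and apply Lemma \ref{lem:null} with $r=\infty$. We have $\sum_{l\le m}\|\Delta_lf\|_\infty\lesssim2^{m\beta}\|f\|_{\bC^{-\beta}}$. Since $\beta-s<1$, we also have $\sum_{m\ge j-2}2^{2j-m}2^{m(\beta-s)}\lesssim2^{j(1+\beta-s)}$. This gives \eqref{tame}. If $s<0$, then in the terms where $g$ has the lower frequency we use $\sum_{l\le m}\|\Delta_lg\|_\infty\lesssim2^{-ms}\|g\|_{\bC^s}$ instead.
\end{proof}

In particular, $B$ extends continuously to a map $\bC^{-\beta}\times\bC^{-\beta}\to\bC^{-1-2\beta}$.

\begin{definition}\label{def:sol}
A solution of \eqref{sqg} is an adapted continuous $\bC^{-\beta}$-valued process such that
\begin{equation}\label{mild}
\theta=X-\sI B(\theta,\theta),\qquad X_t:=S_t\theta_0+Z_t .
\end{equation}
\end{definition}

\begin{lemma}\label{lem:local}
Let $\beta\in(0,\beta_*)$ and $X\in C([0,\infty);\bC^{-\beta})$. The equation $\theta=X-\sI B(\theta,\theta)$ has a unique maximal solution $\theta\in C([0,T^*);\bC^{-\beta})$, and the following hold.
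\begin{enumerate}[(i)]
\item If $T^*<\infty$, then $\|\theta_t\|_{\bC^{-\beta}}$ is unbounded on $[0,T^*)$.
\item Let $X^n\to X$ in $C_T\bC^{-\beta}$, with solutions $\theta^n$. Then $T^*>T$ if and only if a subsequence of $(\theta^n)$ exists on $[0,T]$ and is bounded in $C_T\bC^{-\beta}$. In that case $\theta^n\to\theta$ in $C_T\bC^{-\beta}$.
\item If $X\in C([0,\infty);\bC^s)$ with $s>-\beta$, then $\theta\in C([0,T^*);\bC^s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $a=(1+\beta)/\gamma<1$. By \eqref{schauder} and \eqref{tame}, $\sI B$ is a bilinear map on $C_T\bC^s$ of norm $O(T^{1-a})$ for each $s\ge-\beta$. The contraction principle gives local existence in each of these spaces, uniqueness, and (i). For two solutions we have
$$
\|\theta_t-\theta'_t\|_{\bC^{-\beta}}\lesssim\|X_t-X'_t\|_{\bC^{-\beta}}+\int_0^t\frac{\|\theta_r+\theta'_r\|_{\bC^{-\beta}}\|\theta_r-\theta'_r\|_{\bC^{-\beta}}}{(t-r)^a}\dif r,
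$$
and (ii) follows from the singular Gronwall lemma. Similarly,
$$
\|\theta_t\|_{\bC^s}\lesssim\|X_t\|_{\bC^s}+\int_0^t(t-r)^{-a}\|\theta_r\|_{\bC^{-\beta}}\|\theta_r\|_{\bC^s}\dif r,
$$
so the $\bC^s$ norm cannot explode before $T^*$.
\end{proof}

The solution is obtained by Picard iteration, so it is adapted when $X$ is.

\section{A study of the splitting functional}\label{sec:split}

From now on $\gamma,\alpha,\beta$ are as in Theorem \ref{main}. We fix $\bb,\gamma_1,p,q$ such that
\begin{equation}\label{par}
\begin{gathered}
\beta<\bb<\beta_*,\qquad 1+2\bb-\beta<\gamma,\qquad1+\bb<\gamma_1<\gamma,\\
q\ge p\ge6\vee(2/\bb),\qquad q(\bb-\beta)\ge5.
\end{gathered}
\end{equation}
Put $\mu:=\bb-\beta-2/q$, so that $3/q\le\mu<\frac12$. For $\eps\in(0,1)$ and $L\in\N$, define
$$
b_j:=\eps\,2^{j(\beta+\mu)},\qquad b_j^L:=b_j\,16^{-\max(j-L,0)} .
$$
Note that $2^{2j/q}b_j=\eps2^{j\bb}$. The value of $\eps$ will be fixed in Theorem \ref{th:coer}. No constant below depends on $L$ or on the parameter $K\ge1$, unless we say so.

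\subsection{Optimal splittings}

A \emph{splitting} of a mean-zero distribution $\theta$ is a representation
$$
\theta=w+z,\qquad z=\sum_{j\ge0}\Delta_jz^j,\qquad w\in L^p,\qquad\sum_j\|z^j/b_j\|_q^q<\infty .
$$
The functions $z^j$ need not be localized in frequency. By \eqref{bern} the series converges in $\bC^{-\bb}$, and
\begin{equation}\label{emb}
\|\theta\|_{\bC^{-\bb}}\lesssim\|w\|_p+\eps\sup_j\|z^j/b_j\|_q .
\end{equation}
We measure the size of $\theta$ by
\begin{equation}\label{defV}
V(\theta):=1+\inf\Big\{\|w\|_p^p:\ \theta=w+z\text{ is a splitting with }\sum_j\|z^j/b_j\|_q^q\le1\Big\}.
\end{equation}

\begin{lemma}\label{lem:V}
The function $V$ is lower semicontinuous on $\bC^{-\bb}$. With $M_0=p(1+\beta/\mu)$, we have for all $\theta\in\bC^{-\beta}$,
$$
\|\theta\|_{\bC^{-\bb}}^p\lesssim V(\theta)\le C_\eps\big(1+\|\theta\|_{\bC^{-\beta}}\big)^{M_0}.
$$
\end{lemma}

\begin{proof}
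Bounded sequences of splittings have weakly convergent subsequences in $L^p\times\ell^q(L^q)$, and norms are weakly lower semicontinuous. This proves the first claim. The lower bound is \eqref{emb}.

For the upper bound take $w=\sum_{j\le n}\Delta_j\theta$, with $z^j=\widetilde\Delta_j\theta$ for $j>n$ and $z^j=0$ otherwise. Then
$$
\sum_j\|z^j/b_j\|_q^q\lesssim\big(\eps^{-1}2^{-n\mu}\|\theta\|_{\bC^{-\beta}}\big)^q,\qquad\|w\|_p\lesssim2^{n\beta}\|\theta\|_{\bC^{-\beta}}.
$$
It remains to choose $2^{n\mu}$ of the order of a large multiple of $\eps^{-1}(1+\|\theta\|_{\bC^{-\beta}})$.
\end{proof}

For mean-zero $\theta\in L^p$ we define
\begin{equation}\label{defE}
E(\theta)=E_{K,L}(\theta):=\inf_{(z^j)}\Big\{\frac1p\Big\|\theta-\sum_j\Delta_jz^j\Big\|_p^p+\frac Kq\sum_j\|z^j/b_j^L\|_q^q\Big\}.
\end{equation}
The extra decay of $b_j^L$ only serves to make $z$ regular. Indeed, by \eqref{bern}, the map $(z^j/b_j^L)\mapsto z$ is bounded from $\ell^q(L^q)$ to $C^3(\T^2)$, with a norm that depends on $L$.

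\begin{lemma}\label{lem:min}
The infimum in \eqref{defE} is attained at a unique point, and $(z^j/b_j^L)\in\ell^q(L^q)$ depends continuously on $\theta\in L^p$. For this minimizer put
\begin{equation}\label{defg}
w:=\theta-z,\qquad g:=w\sg{p-1},\qquad g_j:=\Delta_jg,\qquad Y_j:=\|z^j/b_j^L\|_q^q .
\end{equation}
Then
\begin{equation}\label{EL}
g_j=K(b_j^L)^{-q}(z^j)\sg{q-1},\qquad\la g_j,z^j\ra=KY_j,\qquad\|g_j\|_{q'}=K(b_j^L)^{-1}Y_j^{1/q'}.
\end{equation}
If $E(\theta)\le K$, then, with constants independent of $\eps$,
\begin{equation}\label{small}
\|w\|_p^p\le pK,\qquad\sum_jY_j\le q,\qquad\|z^j\|_\infty\lesssim\eps2^{j\bb},\qquad\|\theta\|_{\bC^{-\bb}}\lesssim K^{1/p}.
\end{equation}
\end{lemma}

\begin{proof}
The expression in \eqref{defE} is continuous, coercive and strictly convex on a reflexive space. Hence it has a unique minimizer. The first identity in \eqref{EL} is the Euler--Lagrange equation, and the other two follow from it.

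We have $\frac1q|a|^q\ge\frac1q|b|^q+b\sg{q-1}(a-b)+c|a-b|^q$. So the value at any other point $(\tilde z^j)$ exceeds $E(\theta)$ by at least $cK\sum_j\|(\tilde z^j-z^j)/b_j^L\|_q^q$. If $\theta_n\to\theta$ in $L^p$, the minimizers for $\theta_n$ form a minimizing sequence for $\theta$. This gives the continuity.

The first two bounds in \eqref{small} are immediate, and the last one follows from \eqref{emb}. By \eqref{bern}, $\|g_j\|_\infty\lesssim2^{2j/q'}\|g_j\|_{q'}$. In view of \eqref{EL} and $q'(q-1)=q$, this means that $\|z^j\|_\infty\lesssim2^{2j/q}\|z^j\|_q$. Since $\|z^j\|_q\le q^{1/q}b_j$, the third bound follows.
\end{proof}

\subsection{The coercivity estimate}

For smooth $\theta$ the functions $w$ and $g$ belong to $C^3$. We define the dissipation
\begin{equation}\label{defD}
D(\theta):=\|\Lambda^{\gamma/2}w\sg{p/2}\|_2^2+\|w\|_p^p+K\sum_j2^{j\gamma}Y_j ,
\end{equation}
and observe that $D\ge E$. The following theorem is the main result of this section.

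\begin{theorem}\label{th:coer}
There are $\eps,c_1\in(0,1)$, independent of $K$ and $L$, such that every smooth mean-zero $\theta$ with $E(\theta)\le K$ satisfies
$$
\la g,\Lambda^\gamma\theta+B(\theta,\theta)\ra\ge c_1D(\theta).
$$
\end{theorem}

The $L^p$ dissipation controls increments of $w$ only with the weight $|w|^{p-2}$, and the Riesz transform is not known to be bounded for this weight. The next lemma provides what we need instead.

\begin{lemma}\label{lem:riesz}
Let $w\in C^3$ have mean zero, and put $v=R^\perp w$, $g=w\sg{p-1}$ and $f=w\sg{p/2}$. Then for all $h\in\R^2$,
$$
\big\||\delta_hv|\,|\delta_hg|\big\|_1\lesssim|h|^{\gamma_1}\|\Lambda^{\gamma/2}f\|_2^2 .
$$
\end{lemma}

\begin{proof}
Let $h\ne0$ and $\mathcal D:=\|\Lambda^{\gamma/2}f\|_2^2$. By \eqref{elem} we have, pointwise and for every $y\in\R^2$,
$$
|w|^{p/2-1}|\delta_yw|\lesssim|\delta_yf|,\qquad|\delta_yw|\lesssim|\delta_yf|^{2/p},
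$$
and
$$
|\delta_hg|\lesssim|\delta_hf|\big(|w|+|\delta_hw|\big)^{p/2-1}\lesssim|\delta_hf|\big(|w|^{p/2-1}+|\delta_hf|^{1-2/p}\big).
$$
Therefore
$$
|\delta_yw||\delta_hg|\lesssim|\delta_yf||\delta_hf|+|\delta_yf|^{2/p}|\delta_hf|^{2-2/p}.
$$
H\"older's inequality and \eqref{incr} with $s=\gamma_1$ now yield
\begin{equation}\label{two}
\|\delta_yw\,\delta_hg\|_1\lesssim\mathcal D\,|h|^{\gamma_1}\,\omega(|y|/|h|),\qquad\omega(r):=r^{\gamma_1/2}+r^{\gamma_1/p}.
\end{equation}

There is a vector-valued Schwartz function $\Psi$ with zero integral such that, with $\Psi_l=4^l\Psi(2^l\cdot)$,
$$
\Delta_lv(x)=\int_{\R^2}\Psi_l(y)w(x+y)\dif y=\int_{\R^2}\Psi_l(y)\,\delta_yw(x)\dif y .
$$
We distinguish two ranges of $l$.
\begin{enumerate}[$\bullet$]
\item Let $2^l|h|>1$. By \eqref{two},
$$
\big\||\Delta_lv||\delta_{\pm h}g|\big\|_1\lesssim\mathcal D|h|^{\gamma_1}(2^l|h|)^{-\gamma_1/p}.
$$
Since $\||\Delta_lv(\cdot+h)||\delta_hg|\|_1=\||\Delta_lv||\delta_{-h}g|\|_1$, the same bound holds for $\||\delta_h\Delta_lv||\delta_hg|\|_1$.
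\item Let $2^l|h|\le1$. Then $\delta_h\Delta_lv(x)=\int(\Psi_l(y-h)-\Psi_l(y))\,\delta_yw(x)\dif y$, and
$$
|\Psi_l(y-h)-\Psi_l(y)|\lesssim2^l|h|\,4^l(1+2^l|y|)^{-4}.
$$
By \eqref{two}, $\||\delta_h\Delta_lv||\delta_hg|\|_1\lesssim\mathcal D|h|^{\gamma_1}(2^l|h|)^{1-\gamma_1/2}$.
\end{enumerate}
Because $\gamma_1<2$, both bounds are summable in $l$, with sums $\lesssim\mathcal D|h|^{\gamma_1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:coer}]
The constants in this proof do not depend on $\eps$.

{\bf (Dissipation)} By \eqref{EL}, $z^j$ is a positive multiple of $g_j\sg{q'-1}$. We apply Lemma \ref{lem:pos} to $w$ with $r=p$ and $j=0$, and to $g_j$ with $r=q'$. This gives
\begin{equation}\label{diss}
\la g,\Lambda^\gamma\theta\ra=\la\Lambda^\gamma w,g\ra+\sum_j\la\Lambda^\gamma g_j,z^j\ra\ge c\,D(\theta).
\end{equation}
In particular $D(\theta)$ is finite.

{\bf (Transport)} With $v=R^\perp w$, we have
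$$
\la g,B(\theta,\theta)\ra=\la g,R^\perp\theta\cdot\nabla w\ra+\la g,v\cdot\nabla z\ra+\la g,B(z,z)\ra=:I_1+I_2+I_3 .
$$
\begin{enumerate}[$\bullet$]
\item Since $g\nabla w=\frac1p\nabla|w|^p$ and $R^\perp\theta$ is divergence free, $I_1=0$.

\item For the same reason $\la v\cdot\nabla g_j,z^j\ra=0$, because $z^j\nabla g_j$ is a multiple of $\nabla|g_j|^{q'}$. Hence
$$
I_2=-\sum_j\la\Delta_j(v\cdot\nabla g),z^j\ra=-\sum_j\la\Delta_j(v\cdot\nabla g)-v\cdot\nabla g_j,z^j\ra .
$$
As in \cite{CET94}, we write the commutator in terms of increments. Since $\delta_hv(x)$ is divergence free in $h$,
\begin{align*}
\big(\Delta_j(v\cdot\nabla g)-v\cdot\nabla g_j\big)(x)&=\int\psi_j(h)\,\delta_hv(x)\cdot\nabla_h\big(\delta_hg(x)\big)\dif h\\
&=-\int\nabla\psi_j(h)\cdot\delta_hv(x)\,\delta_hg(x)\dif h .
\end{align*}
By Lemma \ref{lem:riesz}, its $L^1$ norm is $\lesssim2^{j(1-\gamma_1)}D(\theta)$. Using \eqref{small} and $1+\bb<\gamma_1$, we obtain
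$$
|I_2|\lesssim\eps\sum_j2^{j(\bb+1-\gamma_1)}D(\theta)\lesssim\eps D(\theta).
$$

\item We have $I_3=\sum_j\la g_j,\widetilde\Delta_jB(z,z)\ra$. By \eqref{small}, $\sum_{l\le m}\|\Delta_lz^l\|_\infty\lesssim\eps2^{m\bb}$. So Lemma \ref{lem:null} with $r=q$ gives
$$
\|\widetilde\Delta_jB(z,z)\|_q\lesssim\eps\sum_{m\ge j-3}2^{2j-m}2^{m\bb}\,b_m^LY_m^{1/q}.
$$
For $m\ge j-3$ we have $b_m^L\lesssim2^{(m-j)\bb}b_j^L$. Hence, by \eqref{EL},
$$
|I_3|\lesssim\eps K\sum_j\sum_{m\ge j-3}2^{j(1+\bb)}2^{-(m-j)(1-2\bb)}Y_j^{1/q'}Y_m^{1/q}.
$$
Now $Y_j^{1/q'}Y_m^{1/q}\le Y_j+Y_m$ and $2^{j(1+\bb)}\lesssim2^{j\gamma}\wedge2^{m\gamma}$. Since $\bb<\frac12$, it follows that $|I_3|\lesssim\eps K\sum_j2^{j\gamma}Y_j\le\eps D(\theta)$.
\end{enumerate}
Thus $|\la g,B(\theta,\theta)\ra|\le C\eps D(\theta)$. In view of \eqref{diss}, it suffices to take $\eps$ small.
\end{proof}

From now on $\eps$ and $c_1$ are fixed, and constants may depend on them.

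\section{SQG equations with smooth noise}\label{sec:smooth}

In this section $\theta$ is the maximal solution of \eqref{sqg} with $W$ replaced by $W^L$ and with a smooth deterministic initial value. By Lemma \ref{lem:local}(iii), $\theta$ is continuous with values in every $\bC^s$ up to its explosion time $T^*$, and it solves the equation in the strong sense. We write $E_t=E_{K,L}(\theta_t)$, and similarly $D_t$, $w_t$, $g_t$ and $Y_j(t)$. Set
$$
T:=32q/c_1,\qquad\kappa:=\mu/(4p).
$$

\begin{theorem}\label{th:apriori}
There is a $K_0\ge8$ with the following property. If $K\ge K_0$, $L\in\N$ and $E_0\le K/3$, then with probability at least $1-2e^{-K^\kappa}$,
$$
T^*>T,\qquad\sup_{t\le T}E_t\le K,\qquad E_T\le\frac K{8q}.
$$
\end{theorem}

Let $\tau:=T\wedge\inf\{t<T^*:E_t\ge K\}$. By \eqref{small} and Lemma \ref{lem:local}(i), applied in $\bC^{-\bb}$, we have $\tau<T^*$. Define the martingale
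$$
\mathcal M_t:=\int_0^{t\wedge\tau}\la g_r,\dif W^L_r\ra .
$$
The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:ito}
Let $J\ge0$ be an integer. Almost surely, for all $0\le s\le t\le\tau$,
\begin{align*}
E_t-E_s\le{}&-\int_s^t\la g_r,\Lambda^\gamma\theta_r+B(\theta_r,\theta_r)\ra\dif r+\mathcal M_t-\mathcal M_s\\
&+C\int_s^t\Big(8^J\|w_r\|_p^{p-2}+K\sum_{j>J}2^{j\gamma}2^{-2j\mu}Y_j(r)^{1-2/q}\Big)\dif r,
\end{align*}
where $C$ does not depend on $J$, $K$ or $L$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:apriori}]
Choose $J$ with $2^J\le K^{1/(2p)}<2^{J+1}$. Since $\mu<\frac12$,
\begin{equation}\label{J}
8^JK^{-2/p}+2^{-J}+2^{-2J\mu}\lesssim K^{-4\kappa}.
\end{equation}

{\bf (Drift)} By Young's inequality and $q\mu\ge3$,
$$
C2^{-2j\mu}Y_j^{1-2/q}\le\tfrac{c_1}2Y_j+C'2^{-3j}.
$$
Also $\sum_{j>J}2^{j(\gamma-3)}\lesssim2^{-J}$, and $\|w\|_p^{p-2}\lesssim K^{1-2/p}$ on $[0,\tau]$. Lemma \ref{lem:ito}, Theorem \ref{th:coer} and \eqref{J} therefore give, for $s\le t\le\tau$,
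\begin{equation}\label{drift}
E_t-E_s\le-\frac{c_1}2\int_s^tD_r\dif r+CK^{1-4\kappa}(t-s)+\mathcal M_t-\mathcal M_s .
\end{equation}

{\bf (Martingale)} We treat the modes with $|k|\le2^J$ and $|k|>2^J$ separately. By {\bf (H)}, together with $\alpha<\beta$ and $2\beta+\gamma\le3$, we have on $[0,\tau]$,
$$
\frac{\dif[\mathcal M]_t}{\dif t}=\sum_{|k|\le2^L}\sigma_k^2\la g,e_k\ra^2\lesssim8^J\|g\|_1^2+\sum_{J\le j\le L}2^{j(2\beta+\gamma-2)}\|g_j\|_2^2 .
$$
Here $\|g\|_1\le\|w\|_p^{p-1}\lesssim K^{1-1/p}$. For $j\le L$, we get from \eqref{bern} and \eqref{EL} that
$$
\|g_j\|_2^2\lesssim4^j\|g_j\|_{q'}^2=4^jK^2b_j^{-2}Y_j^{2/q'}\lesssim K^22^{j(2-2\beta-2\mu)}Y_j ,
$$
where we used $Y_j\le q$ and $2/q'\ge1$. Hence, by \eqref{J},
\begin{equation}\label{qv}
\dif[\mathcal M]_t\le CK^{1-4\kappa}(K+D_t)\dif t .
\end{equation}
For $\lambda,\rho>0$, the exponential martingale inequality shows that $|\mathcal M_t|\le\rho+\frac\lambda2[\mathcal M]_t$ for all $t$, outside an event of probability $2e^{-\lambda\rho}$. We take $\lambda=K^{2\kappa-1}$ and $\rho=K^{1-\kappa}$. By \eqref{qv}, with probability at least $1-2e^{-K^\kappa}$,
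\begin{equation}\label{mart}
|\mathcal M_t|\le K^{1-\kappa}+CK^{-2\kappa}\int_0^t(K+D_r)\dif r,\qquad t\le\tau .
\end{equation}

{\bf (Conclusion)} We work on the event \eqref{mart} and take $K_0$ large. By \eqref{drift} with $s=0$,
$$
E_t+\frac{c_1}4\int_0^tD_r\dif r\le\frac K3+CK^{1-\kappa}\le\frac K2,\qquad t\le\tau .
$$
Since $E_t$ is continuous, $\tau=T$. Moreover $\int_0^TD_r\dif r\le2K/c_1$, so \eqref{mart} gives $\sup_t|\mathcal M_t|\le CK^{1-\kappa}$. As $E\le D$, there is an $s\in[0,T]$ with $E_s\le2K/(c_1T)=K/(16q)$. Applying \eqref{drift} on $[s,T]$, we obtain
$$
E_T\le\frac K{16q}+CK^{1-\kappa}\le\frac K{8q}.\qedhere
$$
\end{proof}

\section{SQG equations with distribution-valued noise}\label{sec:rough}

We now remove the cutoff. Let $\theta_0\in\bC^{-\beta}$, and let $\theta$ be the maximal solution of \eqref{mild} in $\bC^{-\bb}$, with explosion time $T^*$. By Lemmas \ref{lem:Z} and \ref{lem:local}(iii), $\theta$ is continuous in $\bC^{-\beta}$ on $[0,T^*)$.

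\begin{proposition}\label{prop:key}
Let $K\ge K_0\vee V(\theta_0)$. With probability at least $1-2e^{-K^\kappa}$,
$$
T^*>T,\qquad\|\theta\|_{C_T\bC^{-\bb}}\le CK^{1/p},\qquad V(\theta_T)\le K/4 .
$$
\end{proposition}

\begin{proof}
Choose a splitting $\theta_0=w_0+\sum_j\Delta_jz_0^j$ with $\|w_0\|_p^p\le K$ and $\sum_j\|z_0^j/b_j\|_q^q\le1$. Put
$$
\theta_0^L:=e^{\Delta/L}w_0+\sum_{j\le L}\Delta_jz_0^j .
$$
This function is smooth, and $\theta_0^L\to\theta_0$ in $\bC^{-\bb}$ by \eqref{emb}. Furthermore $E_{K,L}(\theta_0^L)\le K/p+K/q\le K/3$. Let $\theta^L$ be the solution with initial value $\theta_0^L$ and noise $W^L$, and let $A_L$ be the event in Theorem \ref{th:apriori}.

On $A_L$ we have $\|\theta^L\|_{C_T\bC^{-\bb}}\le CK^{1/p}$ by \eqref{small}. In addition, the minimizer for $\theta_T^L$ satisfies $\|w\|_p^p\le K/8$ and $\sum_jY_j\le1$. Since $b_j^L\le b_j$, this gives $V(\theta_T^L)\le1+K/8\le K/4$.

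The event that infinitely many $A_L$ occur has probability at least $1-2e^{-K^\kappa}$. On this event Lemmas \ref{lem:Z} and \ref{lem:local}(ii) show that $T^*>T$ and that $\theta^L\to\theta$ in $C_T\bC^{-\bb}$. Both bounds pass to the limit, the second one by Lemma \ref{lem:V}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\bf (Existence and uniqueness)} Letting $K\to\infty$ in Proposition \ref{prop:key}, we see that $T^*>T$ almost surely. The value $\theta_T$ lies in $\bC^{-\beta}$ and is independent of the increments of $W$ after time $T$. So we can restart from $\theta_T$, and by induction $T^*=\infty$ almost surely. Uniqueness and the convergence of the solutions driven by $W^L$ follow from Lemmas \ref{lem:Z} and \ref{lem:local}. Uniqueness and the independence of the increments of $W$ also show that $\theta$ is a Markov process on $\bC^{-\beta}$.

{\bf (Moments)} Integrating the tail bounds of Proposition \ref{prop:key} over $K\ge K_0\vee V(\theta_0)$, we find for every $m\ge1$,
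\begin{equation}\label{lyap}
\mE V(\theta_T)^m\le4^{-m}V(\theta_0)^m+C_m,\qquad\mE\|\theta\|_{C_T\bC^{-\bb}}^{pm}\le C_mV(\theta_0)^m .
\end{equation}
By the Markov property, it follows that
\begin{equation}\label{unif}
\sup_{n\ge0}\mE\sup_{t\in[nT,(n+1)T]}\|\theta_t\|_{\bC^{-\bb}}^{pm}\le C_mV(\theta_0)^m .
\end{equation}
It remains to replace $\bb$ by $\beta$. We use \eqref{tame} in $\bC^{-\bb}$, and \eqref{schauder} with $r=1+2\bb-\beta<\gamma$. For $s\le t\le s+2T$ they give
$$
\|\theta_t\|_{\bC^{-\beta}}\lesssim\|S_{t-s}\theta_s\|_{\bC^{-\beta}}+\sup_{r\in[s,t]}\|\theta_r\|_{\bC^{-\bb}}^2+\|Z_t-S_{t-s}Z_s\|_{\bC^{-\beta}} .
$$
For $t\le T$ we take $s=0$, and the first term is $\lesssim\|\theta_0\|_{\bC^{-\beta}}$. For $t\in[nT,(n+1)T]$ with $n\ge1$ we take $s=(n-1)T$, and the first term is $\lesssim\|\theta_s\|_{\bC^{-\bb}}$. The process $t\mapsto Z_{s+t}-S_tZ_s$ has the law of $Z$. Hence \eqref{mom} follows from \eqref{unif} and Lemmas \ref{lem:Z} and \ref{lem:V}.
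\end{proof}

\section{Application to space-time white noise}\label{sec:white}

Let $\sigma_k\equiv1$, $\gamma\in(\frac43,2]$ and $\beta\in(1-\frac\gamma2,\beta_*)$. Then {\bf (H)} holds for any $\alpha\in(1-\frac\gamma2,\beta)$, so Theorem \ref{main} applies. For the long-time behaviour we use the following form of Harris' theorem (see \cite{HM11,HMS11}).

\begin{theorem}\label{harris}
Let $P$ be a Markov kernel on a Polish space, and let $V\ge1$ be a finite measurable function with $PV\le\rho V+C$ for some $\rho<1$. Suppose that for every $R$ there is an $\eta>0$ such that $d_{\rm TV}(P(x,\cdot),P(y,\cdot))\le1-\eta$ whenever $V(x)\vee V(y)\le R$. Then $P$ has a unique invariant probability measure $\pi$, and $d_{\rm TV}(P^n(x,\cdot),\pi)\le C'e^{-cn}V(x)$ for some $C',c>0$.
\end{theorem}

We verify the second hypothesis by a Girsanov coupling, in the spirit of \cite{HM18}.

\begin{lemma}\label{lem:couple}
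For every $R\ge1$ there is an $\eta>0$ such that $d_{\rm TV}(P_T(x,\cdot),P_T(y,\cdot))\le1-\eta$ for all $x,y\in\bC^{-\beta}$ with $\|x\|_{\bC^{-\bb}},\|y\|_{\bC^{-\bb}}\le R$.
\end{lemma}

\begin{proof}
Let $t_0\le T$ be small, depending only on $R$. We may assume that the event $A:=\{\|Z\|_{C_{t_0}\bC^{-\bb}}<1\}$ has probability at least $\frac12$. Put $\tau:=t_0\wedge\inf\{t:\|Z_t\|_{\bC^{-\bb}}\ge1\}$. Fix a smooth function $\chi:[0,t_0]\to[0,1]$ with $\chi=1$ on $[0,t_0/2]$ and $\chi(t_0)=0$.

Let $\theta$ be the solution starting from $x$. If $t_0$ is small, the contraction argument of Lemma \ref{lem:local} shows that $\|\theta\|_{\bC^{-\bb}}\lesssim R$ on $[0,\tau]$. It also gives an adapted mild solution of
$$
\partial_tv+\Lambda^\gamma v+B(2\theta+\chi v,v)=0,\qquad v(0)=y-x,
$$
with $\|v\|_{\bC^{-\bb}}\lesssim R$ on $[0,\tau]$.

This equation contains no additive noise, and $v$ becomes a function. Indeed, suppose that $v$ is bounded in $\bC^s$ on $[t_1,\tau]$, where $-\bb\le s<0$. By the last statement of Corollary \ref{cor:B} and by \eqref{schauder}, $v$ is then bounded in $\bC^{s'}$ on $[t_2,\tau]$ for all $t_2>t_1$ and $s'<s+\gamma-1-\bb$. The bounds are deterministic and depend only on $R$, the times and the exponents. After finitely many steps we reach a positive exponent, and so $\|v_t\|_2\le C_R$ for $t_0/2\le t\le\tau$.

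Consequently $h:=\chi'v\mathbf 1_{[0,\tau]}$ is adapted, and $\int_0^{t_0}\|h\|_2^2\dif t\le H$ with a constant $H=H(R)$. Since
$$
B(\theta+\chi v,\theta+\chi v)=B(\theta,\theta)+\chi B(2\theta+\chi v,v),
$$
the process $\theta+\chi v$ solves \eqref{sqg} on $[0,\tau]$, with initial value $y$ and noise $W':=W+\int_0^\cdot h\,\dif t$. On $A$ it equals $\theta$ at time $t_0$. By Girsanov's theorem, $W'$ is a cylindrical Wiener process under the measure $G\,\mP$, where
$$
G:=\exp\Big(-\int_0^{t_0}\la h,\dif W\ra-\frac12\int_0^{t_0}\|h\|_2^2\dif t\Big).
$$
By uniqueness, $P_{t_0}(x,\cdot)$ and $P_{t_0}(y,\cdot)$ therefore both dominate the measure
$$
\Gamma\mapsto\mE\big[(1\wedge G)\mathbf 1_A\mathbf 1_\Gamma(\theta_{t_0})\big].
$$
We have $\mE G^{-1}\le e^H$, so $\mP(G<e^{-H}/4)\le\frac14$. Hence this measure has mass at least $\eta:=e^{-H}/16$. This proves the claim at time $t_0$. It persists at time $T$, because Markov kernels do not increase $d_{\rm TV}$.
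\end{proof}

\begin{proof}[Proof of Theorem \ref{white}]
We apply Theorem \ref{harris} to $P=P_T$ on $\bC^{-\beta}$, with $V$ from \eqref{defV}. By Lemma \ref{lem:V}, $V$ is finite and measurable, and its sublevel sets are bounded in $\bC^{-\bb}$. The two hypotheses are \eqref{lyap} with $m=1$ and Lemma \ref{lem:couple}. So $P_T$ has a unique invariant probability measure $\pi$.

For each $t$ the measure $\pi P_t$ is also invariant for $P_T$, and hence equals $\pi$. The distance $d_{\rm TV}(P_t(\theta_0,\cdot),\pi)$ is nonincreasing in $t$. Together with the upper bound on $V$ in Lemma \ref{lem:V}, this gives the stated rate. Finally, $P_t(0,\cdot)\to\pi$ in total variation, so \eqref{mom} and monotone convergence show that $\pi$ has moments of all orders.
\end{proof}

\appendix
\section{An It\^o inequality for the splitting functional}\label{app}

We do not need $E$ to be twice differentiable. Since it is an infimum, any competitor gives an upper Taylor bound.

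\begin{proof}[Proof of Lemma \ref{lem:ito}]
Write
$$
W^L=\zeta+\sum_{J<j\le L+1}\Delta_j\zeta^j,\qquad\zeta:=\sum_{j\le J}\Delta_jW^L,\qquad\zeta^j:=\widetilde\Delta_jW^L .
$$
These are finite-dimensional Wiener processes. By {\bf (H)} and Gaussian moment equivalence,
\begin{equation}\label{gauss}
\mE\|\zeta_1\|_p^2\lesssim2^{J(2\beta+\gamma)}\le8^J,\qquad\mE\|\zeta_1^j/b_j^L\|_q^2\lesssim2^{j(2\beta+\gamma)}b_j^{-2}\lesssim2^{j\gamma}2^{-2j\mu}.
\end{equation}

Fix $s<t$ and work on the event $\{t\le\tau\}$. Let $(t_i)$ be the uniform partition of $[s,t]$ with mesh $\varrho$, and let $\partial_i$ denote the increment over $[t_i,t_{i+1}]$. Then $\partial_i\theta=a_i+\partial_iW^L$, where
$$
a_i:=-\int_{t_i}^{t_{i+1}}\big(\Lambda^\gamma\theta+B(\theta,\theta)\big)\dif r .
$$
For each fixed realization, $\|a_i\|_p=O(\varrho)$ uniformly in $i$.

Let $w,z^j,g,Y_j$ refer to the minimizer at time $t_i$. As a competitor at time $t_{i+1}$ we use $z^j+\partial_i\zeta^j$ for $J<j\le L+1$, and $z^j$ for the other $j$. The corresponding remainder is $w+a_i+\partial_i\zeta$. For $r\ge2$,
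$$
\tfrac1r|a+b|^r\le\tfrac1r|a|^r+a\sg{r-1}b+C\big(|a|^{r-2}b^2+|b|^r\big).
$$
By \eqref{EL}, the first order terms add up to
$$
\la g,a_i+\partial_i\zeta\ra+\sum_j\la g_j,\partial_i\zeta^j\ra=\la g,\partial_i\theta\ra .
$$
H\"older's inequality then gives
\begin{align*}
\partial_iE\le\la g,\partial_i\theta\ra&+C\Big(\|w\|_p^{p-2}\big(\|a_i\|_p^2+\|\partial_i\zeta\|_p^2\big)+\|a_i\|_p^p+\|\partial_i\zeta\|_p^p\Big)\\
&+CK\sum_{J<j\le L+1}\Big(Y_j^{1-2/q}\|\partial_i\zeta^j/b_j^L\|_q^2+\|\partial_i\zeta^j/b_j^L\|_q^q\Big).
\end{align*}

We sum over $i$ and let $\varrho\to0$. By Lemma \ref{lem:min}, the processes $g\in L^{p'}$, $\|w\|_p$ and $Y_j$, stopped at $\tau$, are continuous, adapted and bounded. The following limits hold in probability.
\begin{enumerate}[$\bullet$]
\item The sum of the terms $\la g,\partial_i\theta\ra$ converges to the first line on the right-hand side in Lemma \ref{lem:ito}.
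\item The sums involving $\|a_i\|_p^2$ and the $p$-th and $q$-th powers tend to zero, since $p,q>2$.
\item The variables $\|\partial_i\zeta\|_p^2-\varrho\,\mE\|\zeta_1\|_p^2$ are martingale differences with variance $O(\varrho^2)$. Hence
$$
\sum_i\|w_{t_i}\|_p^{p-2}\|\partial_i\zeta\|_p^2\to\mE\|\zeta_1\|_p^2\int_s^t\|w_r\|_p^{p-2}\dif r .
$$
The same argument applies to each of the finitely many $\zeta^j$.
\end{enumerate}
Together with \eqref{gauss}, this proves the inequality almost surely for fixed $s,t$. By continuity it holds for all $s\le t\le\tau$ simultaneously.
\end{proof}

\begin{thebibliography}{HLZZ24}

\bibitem[BCD11]{BCD11} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem[BLW24]{BLW24} F. Bechtold, T. Lange and J. Wichmann, On convex integration solutions to the surface quasi-geostrophic equation driven by generic additive noise, \emph{Electron. J. Probab.} 29 (2024).

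\bibitem[CV10]{CV10} L. Caffarelli and A. Vasseur, Drift diffusion equations with fractional diffusion and the quasi-geostrophic equation, \emph{Ann. of Math.} 171 (2010).

\bibitem[Cal90]{Cal90} C. P. Calder\'on, Existence of weak solutions for the Navier--Stokes equations with initial data in $L^p$, \emph{Trans. Amer. Math. Soc.} 318 (1990).

\bibitem[CMZ07]{CMZ07} Q. Chen, C. Miao and Z. Zhang, A new Bernstein's inequality and the 2D dissipative quasi-geostrophic equation, \emph{Comm. Math. Phys.} 271 (2007).

\bibitem[CET94]{CET94} P. Constantin, W. E and E. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, \emph{Comm. Math. Phys.} 165 (1994).

\bibitem[CMT94]{CMT94} P. Constantin, A. Majda and E. Tabak, Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar, \emph{Nonlinearity} 7 (1994).

\bibitem[CW99]{CW99} P. Constantin and J. Wu, Behavior of solutions of 2D quasi-geostrophic equations, \emph{SIAM J. Math. Anal.} 30 (1999).

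\bibitem[CC04]{CC04} A. C\'ordoba and D. C\'ordoba, A maximum principle applied to quasi-geostrophic equations, \emph{Comm. Math. Phys.} 249 (2004).

\bibitem[DD02]{DD02} G. Da Prato and A. Debussche, Two-dimensional Navier--Stokes equations driven by a space-time white noise, \emph{J. Funct. Anal.} 196 (2002).

\bibitem[ES26]{ES26} S. Esquivel and F. Schwarzfischer, A priori bounds for the generalized parabolic Anderson model in the full subcritical regime, arXiv:2608.22911.

\bibitem[FS21]{FS21} P. Forstner and M. Saal, Surface quasi-geostrophic equation driven by space-time white noise, arXiv preprint, 2021.

\bibitem[GP02]{GP02} I. Gallagher and F. Planchon, On global infinite energy solutions to the Navier--Stokes equations in two dimensions, \emph{Arch. Ration. Mech. Anal.} 161 (2002).

\bibitem[GH19]{GH19} M. Gubinelli and M. Hofmanov\'a, Global solutions to elliptic and parabolic $\Phi^4$ models in Euclidean space, \emph{Comm. Math. Phys.} 368 (2019).

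\bibitem[Hai14]{Hai14} M. Hairer, A theory of regularity structures, \emph{Invent. Math.} 198 (2014).

\bibitem[HM11]{HM11} M. Hairer and J. Mattingly, Yet another look at Harris' ergodic theorem for Markov chains, in \emph{Seminar on Stochastic Analysis, Random Fields and Applications VI}, Birkh\"auser, 2011.

\bibitem[HM18]{HM18} M. Hairer and J. Mattingly, The strong Feller property for singular stochastic PDEs, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018).

\bibitem[HMS11]{HMS11} M. Hairer, J. Mattingly and M. Scheutzow, Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations, \emph{Probab. Theory Related Fields} 149 (2011).

\bibitem[HR24]{HR24} M. Hairer and T. Rosati, Global existence for perturbations of the 2D stochastic Navier--Stokes equations with space-time white noise, \emph{Ann. PDE} 10 (2024).

\bibitem[HZ25]{HZ25} M. Hairer and W. Zhao, Ergodicity of 2D singular stochastic Navier--Stokes equations, \emph{Probab. Math. Phys.} 6 (2025).

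\bibitem[HK07]{HK07} T. Hmidi and S. Keraani, Global solutions of the super-critical 2D quasi-geostrophic equation in Besov spaces, \emph{Adv. Math.} 214 (2007).

\bibitem[HLZZ24]{HLZZ24} M. Hofmanov\'a, X. Luo, R. Zhu and X. Zhu, Surface quasi-geostrophic equation perturbed by derivatives of space-time white noise, \emph{Math. Ann.} 390 (2024).

\bibitem[HZZ23]{HZZ23} M. Hofmanov\'a, R. Zhu and X. Zhu, A class of supercritical/critical singular stochastic PDEs: existence, non-uniqueness, non-Gaussianity, non-unique ergodicity, \emph{J. Funct. Anal.} 285 (2023).

\bibitem[KNV07]{KNV07} A. Kiselev, F. Nazarov and A. Volberg, Global well-posedness for the critical 2D dissipative quasi-geostrophic equation, \emph{Invent. Math.} 167 (2007).

\bibitem[Li13]{Li13} D. Li, On a frequency localized Bernstein inequality and some generalized Poincar\'e-type inequalities, \emph{Math. Res. Lett.} 20 (2013).

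\bibitem[Mar08]{Mar08} F. Marchand, Existence and regularity of weak solutions to the quasi-geostrophic equations in the spaces $L^p$ or $\dot H^{-1/2}$, \emph{Comm. Math. Phys.} 277 (2008).

\bibitem[Res95]{Res95} S. Resnick, \emph{Dynamical problems in non-linear advective partial differential equations}, Ph.D. thesis, University of Chicago, 1995.

\bibitem[RZZ15]{RZZ15} M. R\"ockner, R. Zhu and X. Zhu, Sub and supercritical stochastic quasi-geostrophic equation, \emph{Ann. Probab.} 43 (2015).

\bibitem[SS26]{SS26} J. Sauer and R. Steele, Pathwise global-in-time existence for the generalised KPZ equation in the full subcritical regime, arXiv:2609.09096.

\bibitem[ZZZ22]{ZZZ22} X. Zhang, R. Zhu and X. Zhu, Singular HJB equations with applications to KPZ on the real line, \emph{Probab. Theory Related Fields} 183 (2022).

\end{thebibliography}

\end{document}
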